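\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{endq}{The endpoint question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\II}{\mathbb I}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bs}{\mathbf s}
\newcommand{\bsi}{\boldsymbol\sigma}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\bV}{\mathbf V}
\newcommand{\eps}{\varepsilon}
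\newcommand{\ind}[1]{\mathds 1_{#1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\subjclass[2020]{42B25}
\keywords{discrete maximal function, dimension-free estimates, weak type $(1,1)$}
\title[Endpoint estimates for discrete Euclidean balls]
{Endpoint estimates for discrete maximal functions over Euclidean balls in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the weak type $(1,1)$ constant of the discrete Hardy--Littlewood
maximal function over Euclidean balls in $\ZZ^d$ is $O(\log d)$, and that it is
bounded independently of $d$ when the radii are dyadic. For the supremum over all
radii we obtain a dimension-free inequality of type $L\log\log L$. The latter
contains the recent solution of Stein's question on $\ell^p(\ZZ^d)$ for all $p>1$.
The proof uses Jacobi's triple product to estimate the entropy production of
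smoothed ball averages, although these averages do not form a semigroup.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
For $r>0$ let $B_r:=\{x\in\ZZ^d:|x|\le r\}$, where $|x|$ is the Euclidean norm, and let
\[
\cM_rf(x):=\frac1{|B_r|}\sum_{y\in B_r}f(x-y),\qquad \cM_*f:=\sup_{r>0}|\cM_rf|.
\]
Given a nonempty set $\II\subseteq(0,\infty)$, we denote by $\cC(\II,d)$ the least constant in
\[
\lambda\,\big|\{x\in\ZZ^d:\sup_{r\in\II}|\cM_rf(x)|>\lambda\}\big|
\le\cC(\II,d)\|f\|_1,\qquad f\in\ell^1(\ZZ^d),\quad\lambda>0,
\]
and we put $N(\II):=\sup_{r>0}\#(\II\cap[r,2r])\in[1,\infty]$.

\begin{theorem}\label{thm:1}
There is an absolute constant $C$ such that for all $d\in\ZZ_+$ and all $\II$ we have
\[
\cC(\II,d)\le C\log\big(2\min\{N(\II),d\}\big).
\]
In particular,
\begin{equation}\label{eq:log}
\|\cM_*f\|_{\ell^{1,\infty}(\ZZ^d)}\le C\log(2d)\|f\|_1,
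\end{equation}
and the dyadic maximal function $\sup_{j\in\ZZ}|\cM_{2^j}f|$ is of weak type $(1,1)$
with a constant independent of the dimension.
\end{theorem}

The dependence on $d$ in \eqref{eq:log} can be traded for a very mild dependence on the height of $f$.

\begin{theorem}\label{thm:2}
There is an absolute constant $C$ such that for all $d\in\ZZ_+$, $\lambda>0$ and nonzero
$f\in\ell^1(\ZZ^d)$ we have
\[
\lambda\,|\{\cM_*f>\lambda\}|\le
C\|f\|_1\log\log\Big(10+\frac{\|f\|_2^2}{\lambda\|f\|_1}\Big).
\]
\end{theorem}

\subsection{Historical background and our motivations}
In the 1990's Stein asked whether the norm of $\cM_*$ on $\ell^2(\ZZ^d)$ is bounded
uniformly in $d$. The main steps towards the answer were the following.
\begin{enumerate}[label=\arabic*.]
\item Bourgain, Mirek, Stein and Wr\'obel treated dyadic radii for $p\ge2$ in \cite{BMSW2},
and radii $r\ge Cd$ in \cite{BMSW4}. Niksi\'nski and Wr\'obel \cite{NW} treated radii
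$r\le d^{1/2-\eps}$ for $p\ge2$.
\item Mirek, Szarek and Wr\'obel \cite{MSW} proved dimension-free bounds, for all $p>1$, for
$\sup_{t>0}|G_tf|$. Here $G_t$ is the convolution with the normalized sampled Gaussian, which is
proportional to $e^{-\pi|x|^2/t}$.
\item Jin and Su \cite{JS}, and Hormozi, Niksi\'nski and Wr\'obel \cite{HNW}, recently
answered Stein's question by proving dimension-free bounds for $\cM_*$ for all $p>1$.
\end{enumerate}
This leaves the discrete form of a problem of Stein and Str\"omberg \cite{StStr}.

\begin{endq}
How does the weak type $(1,1)$ constant of $\cM_*$ depend on $d$? Is it bounded?
\end{endq}

Here is what is known at $p=1$.
\begin{enumerate}[label=\arabic*.]
\item For Euclidean balls in $\RR^d$ the bound $O(d)$ of \cite{StStr} was lowered to
$O(\sqrt d\log d)$ by Spector and Stockdale \cite{SS}, who also obtained $O(\log d)$ for the
heat maximal function. The preprint \cite{WYZ} gives $O(\log\log d)$ for balls, together with a
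dimension-free $L\log\log\log L$ inequality.
\item These results pass to $\ZZ^d$ only for large radii. The discrete constant is at least the
continuous one \cite{KMPW}, and we know of no earlier upper bound for it that is smaller than a
power of $d$.
\item Discrete cubes obey dimension-free bounds for all $p>1$ \cite{MSWc}, but their weak type
$(1,1)$ constants grow at least like $d^{1/4}$; see \cite{Ald,IS,KMPW}. So \eqref{eq:log} is not a
formal consequence of the $\ell^p$ theory.
\end{enumerate}
Theorem \ref{thm:1} settles the endpoint question for dyadic radii, and up to one logarithm for all
radii. We have not been able to decide whether the logarithm in \eqref{eq:log} can be removed.

\subsection{Ideas of the proof and its corollaries}
We follow the quantity $\sum_x\log(1+K*f(x))$ as a smoothed ball kernel $K$ expands. For $f\ge0$
it stays between $0$ and $C\|f\|_1$. For the heat semigroup its derivative controls the energy of
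$\log(1+K*f)$, as in Moser's logarithmic estimate \cite{Mo}.

In our setting there is no semigroup. However, Jacobi's triple product writes the sampled Gaussian on
$\ZZ$ as a convolution of three-point kernels $1+s\Delta$ with $0<s<1/4$, and an elementary
inequality (Lemma \ref{lem:three}) shows that every such factor produces entropy as $s$ grows.
To dominate a ball, the Gaussian has to be cut down to a thin shell, which destroys the product
structure. We use a band-limited cutoff in the variable $|x|^2$. The resulting errors are then
small multiples of the energies belonging to translates of the same cutoff, and can be absorbed.
This gives Proposition \ref{pro:ent}, the core of the paper. A first and second moment estimate for
hitting probabilities of a random walk, a classical device of potential theory, turns it into a
maximal inequality.

Complex Gaussians and Jacobi's product were used in \cite{HNW} to estimate Fourier multipliers,
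and the multiplier bounds in our proof of Theorem \ref{thm:2} are of the same kind.
The general plan of proving an energy bound at a fixed level, and then paying a logarithm of the
number of relevant times, appears in a different form in \cite{SS}.

\begin{corollary}\label{cor}
Uniformly in $d\in\ZZ_+$ and $1<p\le2$ we have
\[
|\{\cM_*f>1\}|\lesssim\sum_x|f(x)|\big(\log\log(10+|f(x)|)\big)^2,\qquad
\|\cM_*\|_{\ell^p\to\ell^p}\lesssim\frac1{p-1}\log^2\frac2{p-1}.
\]
These bounds, \eqref{eq:log} and Theorem \ref{thm:2} also hold for $\sup_{t>0}|G_tf|$.
\end{corollary}

\begin{proof}
For $j\ge1$ let $f_j$ be the part of $f$ where $2^{j-2}\le\log\log(10+|f|)<2^{j-1}$.
Theorem \ref{thm:2} gives $|\{\cM_*f_j>1/(2j^2)\}|\lesssim j^22^j\|f_j\|_1$, and the first bound
follows by summation. Apply it to $\lambda^{-1}f\ind{|f|>\lambda}$ to estimate
$|\{\cM_*f>2\lambda\}|$, and integrate in $\lambda$. This yields
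$\|\cM_*f\|_p^p\lesssim\|f\|_p^p\int_1^\infty t^{-p}(\log\log(10+t))^2\,dt$, and hence the second
bound. Finally, $G_t$ is a convex combination of the operators $\cM_r$.
\end{proof}

\section{Notation}

\subsection{Basic notation}
The constants in $\lesssim$ and $\simeq$ are absolute. A small parameter $\eps>0$ is introduced in
Section \ref{sec:shell}. It is always assumed to be below a suitable absolute constant, and until
Section \ref{sec:proof} any dependence on it is displayed. We write $\jap y:=1+|y|$.
The index $i$ runs over $1,\dots,d$, and $a$ runs over the positive odd integers.

\subsection{Differences}
Let $\nabla_iv:=v(\cdot+e_i)-v$, $\Delta_iv:=v(\cdot+e_i)-2v+v(\cdot-e_i)$,
$\Delta:=\sum_i\Delta_i$ and $\dv\Phi:=\sum_i(\Phi_i-\Phi_i(\cdot-e_i))$.
When $i$ is fixed we write $v_\pm:=v(\cdot\pm e_i)$. For $v>0$ we put
\[
\delta_iv:=\frac{v_+-v}{v_++v}=\tanh\big(\tfrac12\nabla_i\log v\big),\qquad
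\cE(v):=\sum_i\|\delta_iv\|_2^2 .
\]
We will use the inequalities
\begin{equation}\label{eq:delta}
|\delta_i(v/v')|\le|\delta_iv|+|\delta_iv'|,\qquad
(\inf v)|\delta_iv|\le|\nabla_iv|\le2(\sup v)|\delta_iv|.
\end{equation}
The heat semigroup $Q_t:=e^{t\Delta}$ satisfies Stein's maximal inequality \cite[Chapter III]{St}
\begin{equation}\label{eq:stein}
\big\|\sup_{t\ge0}|Q_tf|\big\|_2\lesssim\|f\|_2 .
\end{equation}

\subsection{The theta function}
For $\operatorname{Re}\zeta>0$ let
\[
\vartheta(\zeta):=\sum_{l\in\ZZ}e^{-\zeta l^2},\qquad
\gamma_\zeta(x):=\vartheta(\zeta)^{-d}e^{-\zeta|x|^2},\qquad
\bs_a(\zeta):=\frac1{4\cosh^2(a\zeta/2)}.
\]
Jacobi's triple product is the following identity between functions of $l\in\ZZ$:
\begin{equation}\label{eq:jac}
e^{-\zeta l^2}=\vartheta(\zeta)\prod_a(1+\bs_a(\zeta)\Delta)\ind{\{0\}}(l).
\end{equation}
Put $\bsi_a:=-\bs_a'=a\,\bs_a\tanh(a\zeta/2)$. Taking second moments in \eqref{eq:jac} we find
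\[
\bt:=-\vartheta'/\vartheta=2\sum_a\bs_a,\qquad \bV:=-\bt'=2\sum_a\bsi_a .
\]
Throughout, $\beta>0$ is real, and the plain letters $s_a,\sigma_a,\tau,V$ denote the values of these
functions at $\beta$. Thus $\tau$ and $V$ are the mean and the variance of $x_1^2$ under
$\gamma_\beta$. We also write
\[
q:=e^{-\beta},\qquad\rho:=1-q\simeq\min\{\beta,1\},\qquad
\eta_a:=\min\{a\beta,1\},\qquad E_a:=e^{a\rho/100}.
\]

\section{Estimates for the factors of the Gaussian}

Directly from the definitions we have
\begin{equation}\label{eq:size}
s_a\simeq q^a,\quad1-4s_a\simeq\eta_a^2,\quad\sigma_a\simeq a\eta_aq^a,\quad
\tau\simeq q/\rho,\quad V\simeq q/\rho^2 .
\end{equation}
Considering $\beta\le1$ and $\beta\ge1$ separately, we also get
\begin{equation}\label{eq:sums}
\sum_a\sigma_a\eta_a^{-2}E_a^{10}\simeq\sum_a\sigma_a\eta_a^2E_a^{-2}\simeq V .
\end{equation}

\begin{lemma}\label{lem:disc}
There are absolute constants $c>0$ and $c_0\in(0,1/100]$ such that on the disc
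$D_\beta:=\{|\zeta-\beta|\le c_0\rho\}$ we have
\begin{gather}
|4\bs_a|\le1-c\eta_a^2,\quad |\bs_ae^{a(\zeta-\beta)}|\lesssim s_a,\quad
|\bsi_ae^{a(\zeta-\beta)}|\lesssim\sigma_a,\quad
|\bs_a-s_a|\lesssim s_a\eta_a^2E_a,\label{eq:disc1}\\
\sum_a|\bs_a-s_a|\le\tau/4,\qquad|\bV-V|\le V/10,\qquad|e^{-\zeta}-q|\le\rho/10.\label{eq:disc2}
\end{gather}
\end{lemma}

\begin{proof}
Let $|\zeta-\beta|\le\rho/100$. Then
\[
|\cosh(a\zeta/2)|^2=\tfrac12\big(\cosh(a\operatorname{Re}\zeta)+\cos(a\operatorname{Im}\zeta)\big)
\ge1+a^2\beta^2/5 .
\]
It follows that $|1+e^{-a\zeta}|\simeq1$ and $|\tanh(a\zeta/2)|\lesssim\eta_a$. As
$\bs_a=e^{-a\zeta}(1+e^{-a\zeta})^{-2}$ and $1-4\bs_a=\tanh^2(a\zeta/2)$, we obtain
\eqref{eq:disc1} on this larger disc. There $\sum_a\sup|\bs_a|\lesssim\tau$ and $|\bV|\lesssim V$,
so \eqref{eq:disc2} follows from Cauchy's estimates when $c_0$ is small.
\end{proof}

We need to know what is left of the Gaussian after one factor is removed from \eqref{eq:jac}.
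The operator $1+\bs_a(\zeta)\Delta$ is invertible on $\ell^1(\ZZ)$, and we define $P_a$ by
\[
P_a(l,\zeta)e^{-\zeta l^2}:=(1+\bs_a(\zeta)\Delta)^{-1}e^{-\zeta l^2}.
\]
Differentiation of \eqref{eq:jac} in $\zeta$ gives
\begin{equation}\label{eq:der}
(l^2-\bt(\zeta))e^{-\zeta l^2}=\sum_a\bsi_a(\zeta)\Delta\big(P_a(l,\zeta)e^{-\zeta l^2}\big).
\end{equation}
The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:P}
Let $j:=\max\{2|l|+1-a,0\}$. Then $P_a(l,\beta)\ge q^j/4$, and
$|P_a(l,\zeta)|\lesssim|e^{-j\zeta}|$ for $\zeta\in D_\beta$.
\end{lemma}

The following inequality explains why each factor produces entropy.

\begin{lemma}\label{lem:three}
Let $W>0$ and $0<s\le1/4$. Fix $i$ and put $p:=\delta_iW$. Then
\[
\frac{\Delta_iW}{W+s\Delta_iW}\ge2(p-p_-)+\frac{1-4s}2(p^2+p_-^2).
\]
\end{lemma}

\begin{proof}
Call the left-hand side $T_s$, and let $T:=T_{1/4}$. The ratio $W/(W+\frac14\Delta_iW)$ is the
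harmonic mean of $1-p$ and $1+p_-$. Therefore
\[
T=2(p-p_-)+\alpha,\qquad
\alpha:=\frac{2(p+p_-)^2}{2-p+p_-}\in\big[\tfrac12(p+p_-)^2,\,4\big].
\]
Hence $2(p-p_-)^2\le T^2+4\alpha$ and $2(p+p_-)^2\le4\alpha$, so that
$4(p^2+p_-^2)\le T^2+8\alpha$. Moreover,
\[
T_s-T=\frac{1-4s}4\,T^2\,\frac{W+\frac14\Delta_iW}{W+s\Delta_iW}\ge\frac{1-4s}8T^2 .
\]
Thus $T_s-2(p-p_-)\ge\frac{1-4s}8(T^2+8\alpha)$, and the lemma follows.
\end{proof}

\section{Gaussians localized to a shell}\label{sec:shell}

\subsection{Profiles}
Put
\[
b:=\eps\rho,\qquad y(x):=b(|x|^2-\tau d),\qquad\kappa:=b^2Vd\simeq\eps^2qd .
\]
Under $\gamma_\beta$ the function $y(x)$ has mean zero and variance $\kappa$.

By a \emph{profile} we mean a function $\ell$ on $\RR$ which is the sum of a constant, denoted by
$\ell(\infty)$, and an integrable function with spectrum in $[-1,1]$. We write
$\ell(y)=\int e^{-\mathrm i\xi y}\,d\hat\ell(\xi)$. For $F$ holomorphic near $D_\beta$ let
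$\|F\|:=\sup_{D_\beta}|F|$ and
\[
(F\diamond\ell)(y):=\int F(\beta+\mathrm ib\xi)e^{-\mathrm i\xi y}\,d\hat\ell(\xi).
\]
This is again a profile. It is real if $\ell$ is real and $F$ is real on the real axis. Note that
\begin{equation}\label{eq:shift}
(\zeta-\beta)\diamond\ell=-b\ell',\qquad e^{-j(\zeta-\beta)}\diamond\ell=\ell(\cdot+bj).
\end{equation}
Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. By Cauchy's estimates the function
$(F(\beta+\mathrm ib\xi)-F(\beta))\chi(\xi)$ and its first $40$ derivatives are $O(\eps\|F\|)$.
Consequently,
\begin{equation}\label{eq:rep}
F\diamond\ell=F(\beta)\ell+\int_\RR c_F(y')\ell(\cdot-y')\,dy',\qquad
|c_F(y')|\lesssim\eps\|F\|\jap{y'}^{-40}.
\end{equation}
In particular, if $|\ell|\le\varpi$ for a weight with
$\varpi(y+y')\lesssim\jap{y'}^{20}\varpi(y)$, then
\begin{equation}\label{eq:pert}
|F\diamond\ell-F(\beta)\ell|\lesssim\eps\|F\|\varpi,\qquad|\ell'|\lesssim\varpi .
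\end{equation}

Let $k$ be the convolution of $\jap\cdot^{-20}$ with a fixed nonzero nonnegative Schwartz function
whose spectrum lies in $[-1,1]$. Then $k$ is a profile and $k(y)\simeq\jap y^{-20}$.
For any function $\ell$ on $\RR$ put $\cK[\ell](x):=\gamma_\beta(x)\ell(y(x))$. Our kernels are
\[
K^\circ_\beta:=\sqrt\kappa\,\cK[k],\qquad K_{\beta,h}:=\cK[w_h],\qquad
w_h:=1+\sqrt\kappa\,k(\cdot-h),\quad h\in\RR .
\]
Observe that $K_\beta^\circ\le K_{\beta,0}$, and that $w_h$ is an admissible weight in
\eqref{eq:pert}.

\subsection{Size estimates}
Let $\PP$ and $\EE$ refer to the probability measure $\gamma_\beta$.
Since $\EE x_1^6\lesssim q/\rho^3$, the Berry--Esseen theorem gives, for every interval $J$,
\begin{equation}\label{eq:BE}
\PP(y(x)\in J)=\int_J\frac{e^{-y^2/(2\kappa)}}{\sqrt{2\pi\kappa}}\,dy+O(\eps\kappa^{-1/2}).
\end{equation}

\begin{proposition}\label{pro:dom}
There is $\kappa_0=\kappa_0(\eps)$ with the following property. If $\kappa\ge\kappa_0$ and
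$n\in\ZZ_+$ satisfies $b|n-\tau d|\le1$, then
$|B_{\sqrt n}|^{-1}\ind{B_{\sqrt n}}\lesssim_\eps K^\circ_\beta$.
\end{proposition}

\begin{proof}
Let $\gamma^*:=\vartheta(\beta)^{-d}e^{-\beta n}$. If $|x|^2=n-j$ with $j\ge0$, then, as $b\le\beta$,
\[
K^\circ_\beta(x)\gtrsim\sqrt\kappa\,\gamma^*e^{\beta j}\jap{bj}^{-20}\gtrsim\sqrt\kappa\,\gamma^*.
\]
It remains to show that $\gamma^*|B_{\sqrt n}|\gtrsim_\eps\kappa^{-1/2}$.
By \eqref{eq:BE} with $J=[-2,-1]$,
\[
\PP(n-3/b\le|x|^2\le n)\gtrsim\kappa^{-1/2}.
\]
If $\beta\le1$, then $\gamma_\beta\lesssim_\eps\gamma^*$ on this event, and we are done.

If $\beta\ge1$, then $b\simeq\eps$, so $\PP(|x|^2=n')\gtrsim_\eps\kappa^{-1/2}$ for some
$n'\in[n-3/b,n]$. Since $\PP(x_1^2=0)\PP(x_1^2=1)\gtrsim q$, we have
$|\EE e^{\mathrm it|x|^2}|\le e^{-cqdt^2}$ for $|t|\le\pi$. By Fourier inversion, the probabilities
of two consecutive values of $|x|^2$ differ by $O(1/(qd))=O(1/\kappa)$. For large $\kappa_0$ we
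conclude that $\gamma^*|B_{\sqrt n}|\ge\PP(|x|^2=n)\gtrsim_\eps\kappa^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:triv}
Let $\eps^2qd\ge1$ and $h\in\RR$. Then $\|K_{\beta,h}\|_1\lesssim1$. If moreover $f\ge0$,
$u:=1+K_{\beta,h}*f$, and $\ell$ is a profile with $|\ell|\le w_h$, then for each $i$
\[
\Big\|\frac{\nabla_i\cK[\ell]*f}{u+u_+}\Big\|_2^2\lesssim\rho\|f\|_1 .
\]
In particular, $V\cE(u)\lesssim\eps^{-2}\kappa\rho^{-1}\|f\|_1$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:BE} applied to unit intervals. Write $K=K_{\beta,h}$ and
$m(x):=\min\{1,\beta|2x_i+1|\}$. We have $|\nabla_i\cK[\ell]|\lesssim m(K+K_+)$. This is obvious
where $m=1$, and elsewhere it follows from \eqref{eq:pert} and the mean value theorem.
By the Cauchy--Schwarz inequality and $u\ge1$, it suffices to prove
$\sum_xm^2(K+K_+)\lesssim\rho$.

This is clear for $\beta\ge1$. For $\beta\le1$, by symmetry, the sum is at most a constant times
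\[
\frac{\beta^2}d\sum_x(d+|x|^2)K(x)
\lesssim\beta^2\Big(1+\tau+\frac{\sqrt\kappa\,\EE|y(x)|}{bd}\Big)
\le\beta^2(1+\tau+bV)\lesssim\beta .
\]
The last claim is the case $\ell=w_h$.
\end{proof}

\subsection{The evolution equation}
For a profile $\ell$ we have
\[
\cK[\ell](x)=\vartheta(\beta)^{-d}\int e^{-\zeta|x|^2}e^{\mathrm i\xi b\tau d}\,d\hat\ell(\xi),
\qquad\zeta=\beta+\mathrm ib\xi .
\]
Thus identities for complex Gaussians carry over to $\cK[\ell]$. If we set
$\cU_{i,a}[\ell](x):=\cK[P_a(x_i,\cdot)\diamond\ell](x)$, then the definition of $P_a$ gives
\begin{equation}\label{eq:I1}
\cK[\ell]=\cU_{i,a}[\ell]+\Delta_i\,\cU_{i,a}[\bs_a\diamond\ell].
\end{equation}
Next, let
\[
\mu(\zeta):=\frac{\tau-\bt(\zeta)}{(\zeta-\beta)V},\qquad F_a:=\frac{\bsi_a}\mu,\qquad
\tilde\ell:=\frac1\mu\diamond\ell .
\]
We have $\mu(\beta)=1$, $\mu'(\beta)=V'/(2V)$, and $\|\mu-1\|\le1/10$ by \eqref{eq:disc2}.
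Apply \eqref{eq:der} in each coordinate and use
$|x|^2-\bt(\zeta)d=b^{-1}(y(x)+\mathrm i\xi\kappa\mu(\zeta))$. The result is
\begin{equation}\label{eq:I2}
\cD[\ell]:=\sum_{i,a}\Delta_i\,\cU_{i,a}[F_a\diamond\ell]=b^{-1}\cK[y\tilde\ell-\kappa\ell'].
\end{equation}

\begin{proposition}\label{pro:evol}
Suppose that $\eps^2qd\ge\jap h^5$. Then $-\partial_\beta K_{\beta,h}=\cD[w_h+\ell_0]+R$, where
$\ell_0$ is a real integrable profile and
\[
|\ell_0|\lesssim\eps\kappa^{-3/4}w_h,\qquad\|R\|_1\lesssim\rho^{-1}\kappa^{-1/10}.
\]
\end{proposition}

\begin{proof}
Write $w=w_h$ and $k_h=k(\cdot-h)$. Primes on $b,V,\kappa$ denote derivatives in $\beta$.
Since $-\partial_\beta\gamma_\beta=b^{-1}y\gamma_\beta$ and $\partial_\beta y=b^{-1}(b'y+\kappa)$,
\[
-\partial_\beta K_{\beta,h}
=\cK\Big[\frac{yw-(b'y+\kappa)w'}b-\frac{\kappa'}{2\kappa}(w-1)\Big].
\]
Define $\nu$ by $1-1/\mu=(\zeta-\beta)\nu$. Then $\|\nu\|\lesssim1/\rho$ and
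$\kappa'/(2\kappa)=b'/b+\nu(\beta)$. Subtracting \eqref{eq:I2} and using \eqref{eq:shift}, we get
\[
-\partial_\beta K_{\beta,h}-\cD[w]=\sqrt\kappa\,\cK[\mathfrak e],\qquad
\mathfrak e:=-y(\nu\diamond k_h)'-\nu(\beta)k_h-\frac{b'}b(yk_h)'.
\]
Integration by parts shows that $\int\mathfrak e=0$, and \eqref{eq:pert} gives
$|\mathfrak e(y)|\lesssim\rho^{-1}\jap h\jap{y-h}^{-19}$. Therefore
$\ell_0(y):=-b\kappa^{-1/2}\int_{-\infty}^y\mathfrak e$ is an integrable profile, and
\[
|\ell_0(y)|+|\tilde\ell_0(y)|\lesssim\eps\kappa^{-1/2}\jap h\jap{y-h}^{-18}.
\]
As $\jap h\lesssim\kappa^{1/5}$ and $\jap{y-h}^{-18}\lesssim\kappa^{-9/20}w(y)$, the bound for
$\ell_0$ follows. By \eqref{eq:I2} the equation holds with $R:=-b^{-1}\cK[y\tilde\ell_0]$, and
$|y\tilde\ell_0|\lesssim\eps\kappa^{-1/2}\jap h^2\lesssim\eps\kappa^{-1/10}$.
\end{proof}

\section{Dimension-free estimate for the entropy production}

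\begin{proposition}\label{pro:ent}
Let $I\subset(0,\infty)$ be a compact interval of values of $\beta$ on which $\eps^2qd\ge1$, and put
$\Gamma_I:=1+\int_I\rho^{-1}\kappa^{-1/10}\,d\beta$. Let $f\ge0$ be finitely supported and
$u:=1+K_{\beta,0}*f$. Then $-\partial_\beta\log u=\dv\Phi+\Psi$ on $I$, where
\[
\int_I\big(V^{-1}\|\Phi\|_2^2+\|\Psi\|_1+V\cE(u)\big)\,d\beta\lesssim_\eps\Gamma_I\|f\|_1 .
\]
\end{proposition}

We will estimate all the functions $u_h:=1+K_{\beta,h}*f$ at once. Fix $\beta$ and $h$ with
$\eps^2qd\ge\jap h^5$. Write $u=u_h$, $w=w_h$ and $w^*=w+\ell_0$, with $\ell_0$ from Proposition
\ref{pro:evol}. Then
\begin{equation}\label{eq:evolu}
-\partial_\beta u=\sum_{i,a}\Delta_iW_{i,a}+R*f,\qquad
W_{i,a}:=\sigma_a+\cU_{i,a}[F_a\diamond w^*]*f .
\end{equation}
Define
\[
\omega_{i,a}:=\frac{W_{i,a}+s_a\Delta_iW_{i,a}}u
\]
and
\[
A_i^2:=\|\delta_iu_h\|_2^2+\int_\RR\jap{y}^{-20}\|\delta_iu_{h+y}\|_2^2\,dy
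+\kappa^{-3/2}\rho\|f\|_1 .
\]
For the pure Gaussian, that is for $w=w^*=1$, we would have $\omega_{i,a}\equiv\sigma_a$.
The next lemma measures the effect of the cutoff.

\begin{lemma}\label{lem:omega}
We have $W_{i,a}\ge\sigma_a$ and $\|W_{i,a}-\sigma_a\|_1\lesssim\sigma_aE_a\|f\|_1$. Moreover,
\[
\sigma_aE_a^{-2}\lesssim\omega_{i,a}\lesssim\sigma_aE_a^2,\qquad
\|\nabla_i\omega_{i,a}\|_2\lesssim\eps\sigma_aE_a^4A_i .
\]
\end{lemma}

\begin{proof}
We fix $i$ and $a$, drop them from the notation, and argue in three steps.

\smallskip\noindent\textbf{Step 1.} We begin with the pointwise bounds. Let $j=j(x_i)$ be as in
Lemma \ref{lem:P}. By that lemma,
$P(x_i,\zeta)=P(x_i,\beta)e^{-j(\zeta-\beta)}P_0(\zeta)$ with $P_0(\beta)=1$ and
$\|P_0\|\lesssim1$. Put
\[
H(x):=\gamma_\beta(x)P(x_i,\beta)w(y(x)+bj)>0,\qquad v:=1+H*f .
\]
By \eqref{eq:shift} and \eqref{eq:pert},
\begin{equation}\label{eq:UH}
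|\cU[\ell]|\lesssim H\quad\text{for every profile with }|\ell|\le w .
\end{equation}
Let $F$ be one of $1-2\bs$, $\bs$, $F_a$. By Lemma \ref{lem:disc} it has a factorization of the same
kind as $P$, with exponent $j'=0$ in the first case and $j'=a$ in the other two.
Since $\eps$ is small, \eqref{eq:pert} shows that both $\cU[F\diamond w](x)$ and
$\cU[F\diamond w^*](x)$ are positive and comparable to
\[
F(\beta)\gamma_\beta(x)P(x_i,\beta)\,w(y(x)+bj+bj').
\]
A translation by $ba$ changes $w$ by a factor $\lesssim\jap{ba}^{20}\le E$. Now \eqref{eq:I1} reads
\[
K_{\beta,h}=\cU[(1-2\bs)\diamond w]+\cU[\bs\diamond w]_++\cU[\bs\diamond w]_- .
\]
We deduce that $H\lesssim K_{\beta,h}$ and
\begin{equation}\label{eq:uv}
v+sE^{-1}(v_++v_-)\lesssim u\lesssim v+sE(v_++v_-).
\end{equation}
Likewise $\sigma E^{-1}H*f\lesssim W-\sigma\lesssim\sigma E\,H*f$. All claims except the last follow.

\smallskip\noindent\textbf{Step 2.} For $F$ holomorphic near $D_\beta$ put
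\[
X_F:=\frac{F(\beta)+\cK[F\diamond w^*]*f}u,\qquad
Y_F:=\frac{F(\beta)+\cU[F\diamond w^*]*f}u,\qquad Z_F:=\frac{\Delta(uY_F)}u .
\]
We claim that
\begin{equation}\label{eq:X}
\|\nabla X_F\|_2\lesssim\eps\|F\|A .
\end{equation}
Indeed, by \eqref{eq:rep},
\[
X_F=F(\beta)+\int_\RR c_F(y)\frac{u_{h+y}}u\,dy+\frac{\cK[F\diamond\ell_0]*f}u .
\]
By \eqref{eq:delta} we have
$|\nabla(u_{h+y}/u)|\lesssim\jap y^{20}(|\delta u_{h+y}|+|\delta u|)$, which takes care of the
integral. For the last term, note that $|F\diamond\ell_0|\lesssim\eps\kappa^{-3/4}\|F\|w$, and that
\[
|\nabla(g/u)|\le\frac{2|\nabla g|}{u+u_+}+2|\delta u|\qquad\text{whenever }|g|\le u .
\]
An application of Lemma \ref{lem:triv} completes the proof of \eqref{eq:X}.

\smallskip\noindent\textbf{Step 3.} Suppose that $F(\beta)=0$. By \eqref{eq:pert} and
\eqref{eq:UH} we have $|uY_F|\lesssim\eps\|F\|\,H*f$. So \eqref{eq:uv} gives
$|Y_F|\lesssim\eps\|F\|$ and $|(uY_F)_\pm|\lesssim\eps\|F\|Es^{-1}u$. Since
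\[
Z_F-\Delta Y_F=\sum_\pm\frac{u_\pm-u}{u_\pm+u}\Big((Y_F)_\pm+\frac{(uY_F)_\pm}u\Big),
\]
we obtain
\begin{equation}\label{eq:Z}
\|Z_F-\Delta Y_F\|_2\lesssim\eps\|F\|Es^{-1}A .
\end{equation}
Let $S$ be the supremum of $\|\nabla Y_F\|_2$ over all $F$ with $F(\beta)=0$ and $\|F\|\le1$.
It is finite because $H*f\in\ell^1$. Identity \eqref{eq:I1} says that $Y_F=X_F-Z_{\bs F}$.
The operator $\Delta=\Delta_i$ has norm $4$ on $\ell^2$, while $4\|\bs\|\le1-c\eta^2$ and
$\|\bs\|\lesssim sE$. Hence \eqref{eq:X} and \eqref{eq:Z} give
\[
S\le C\eps E^2A+(1-c\eta^2)S,\qquad\text{that is,}\qquad S\lesssim\eps E^2\eta^{-2}A .
\]
Using \eqref{eq:Z} once more,
\[
\|\nabla Z_F\|_2\lesssim\eps\|F\|E^2\eta^{-2}s^{-1}A\qquad\text{if }F(\beta)=0 .
\]
Finally, $W=uY_{F_a}$, so \eqref{eq:I1} yields $\omega=X_{F_a}-Z_{(\bs-s)F_a}$.
As $\|F_a\|\lesssim\sigma E$ and $\|\bs-s\|\lesssim s\eta^2E$, the bound for $\nabla\omega$ follows.
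\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:ent}]
\textbf{Step 1.} Keep $\beta$ and $h$ fixed as above, and put
\[
p_{i,a}:=\delta_iW_{i,a},\qquad
\cQ:=\sum_{i,a}\sigma_a\eta_a^2E_a^{-2}\|p_{i,a}\|_2^2,\qquad \mathcal A:=\sum_iA_i^2 .
\]
By Lemma \ref{lem:omega} we have $\|p_{i,a}\|_1\lesssim E_a\|f\|_1$, which justifies all summations
and absorptions below. Lemma \ref{lem:three} gives, with the indices omitted,
\[
\frac{\Delta W}u\ge2\big(\omega p-(\omega p)_-\big)-2(p\nabla\omega)_-+c\,\omega\eta^2p^2 .
\]
By \eqref{eq:evolu} we may therefore write $-\partial_\beta\log u=\dv\Phi+\Psi_0+\Psi_1$, where
\[
\Phi_i:=2\sum_a\omega_{i,a}p_{i,a},\qquad
\Psi_1:=\frac{R*f}u-2\sum_{i,a}(p_{i,a}\nabla_i\omega_{i,a})(\cdot-e_i),
\]
and
\begin{equation}\label{eq:a}
\Psi_0\ge0,\qquad\|\Psi_0\|_1\gtrsim\cQ .
\end{equation}
From Lemma \ref{lem:omega}, the Cauchy--Schwarz inequality and \eqref{eq:sums} we get
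\begin{equation}\label{eq:b}
\|\Phi\|_2^2\lesssim V\cQ,\qquad
\|\Psi_1\|_1\lesssim\eps(\cQ+V\mathcal A)+\rho^{-1}\kappa^{-1/10}\|f\|_1 .
\end{equation}
Next, $W+s\Delta W$ is a convex combination of three translates of $W$, so
$|\delta(W+s\Delta W)|\le\max\{|p_-|,|p|,|p_+|\}$. Since $u=(W+s\Delta W)/\omega$, inequalities
\eqref{eq:delta} and Lemma \ref{lem:omega} give
$\|\delta_iu\|_2^2\lesssim\|p_{i,a}\|_2^2+\eps^2E_a^{12}A_i^2$ for every $a$.
We multiply by $\sigma_a\eta_a^2E_a^{-2}$ and sum. By \eqref{eq:sums},
\begin{equation}\label{eq:c}
V\cE(u_h)\lesssim\cQ+\eps^2V\mathcal A .
\end{equation}

\smallskip\noindent\textbf{Step 2.} Let $I_h$ be the subinterval of $I$ on which
$\eps^2qd\ge\jap h^5$, and put
\[
D(h):=\int_IV\cE(u_h)\,d\beta,\qquad D^*:=\sup_{h\in\RR}\jap h^{-6}D(h).
\]
Lemma \ref{lem:triv} shows that $D^*<\infty$. Since $\kappa\lesssim\jap h^5$ on $I\setminus I_h$, it
also shows that this set contributes $O(\eps^{-2}\jap h^6\Gamma_I\|f\|_1)$ to $D(h)$.
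By the definition of $A_i$,
\[
\int_{I_h}V\mathcal A\,d\beta\lesssim\jap h^6D^*+\eps^{-2}\Gamma_I\|f\|_1 .
\]
Now sum the equation for $\log u_h$ over $\ZZ^d$ and integrate over $I_h$. The divergence drops out,
and $0\le\sum_x\log u_h\lesssim\|f\|_1$. Hence
\[
\int_{I_h}\|\Psi_0\|_1\,d\beta\le C\|f\|_1+\int_{I_h}\|\Psi_1\|_1\,d\beta .
\]
For small $\eps$, estimates \eqref{eq:a} and \eqref{eq:b} then give
\begin{equation}\label{eq:d}
\int_{I_h}\big(\cQ+\|\Psi_0\|_1+\|\Psi_1\|_1\big)\,d\beta
\lesssim\eps^{-1}\Gamma_I\|f\|_1+\eps\jap h^6D^* .
\end{equation}
Together with \eqref{eq:c} this implies $D^*\le C\eps^{-2}\Gamma_I\|f\|_1+C\eps D^*$.
For small $\eps$ we conclude that $D^*\lesssim_\eps\Gamma_I\|f\|_1$.
Since $I_0=I$, the proposition follows from \eqref{eq:b} and \eqref{eq:d} with $h=0$.
\end{proof}

\section{From entropy production to a maximal inequality}

\begin{proposition}\label{pro:cap}
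Let $0<t_0<t_1$. Let $u_t\ge1$ be functions on $\ZZ^d$ such that $t\mapsto u_t-1$ is a $C^1$ map
from $[t_0,t_1]$ to $\ell^1$. Suppose that $\partial_t\log u=\dv\Phi+\Psi$ and
\[
\|u_{t_0}-1\|_1+\int_{t_0}^{t_1}\big(\|\Phi\|_2^2+\|\Psi\|_1+\cE(u)\big)\,dt\le A .
\]
Then for every finite nonempty $\cT\subset[t_0,t_1]$ we have
\[
\big|\{\max_{T\in\cT}u_T>2\}\big|\lesssim A\log(2N(\cT)).
\]
\end{proposition}

\begin{proof}
Call the set on the left $\Omega$, and split it into disjoint sets
$\Omega_T\subseteq\{u_T>2\}$, $T\in\cT$. Let $(X_t)_{t\ge t_0}$ be the random walk generated by
$\Delta$, started from the counting measure. Put $Z:=\sum_T\ind{\Omega_T}(X_T)$, and let
$\mathfrak c$ be the measure of the set of paths with $Z>0$. The integral of $Z$ is $|\Omega|$, so
the Cauchy--Schwarz inequality gives
\[
|\Omega|^2\le\mathfrak c\,\Sigma,\qquad
\Sigma:=\sum_{T,T'}\big(\ind{\Omega_T},Q_{|T-T'|}\ind{\Omega_{T'}}\big),
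\]
where $(\cdot,\cdot)$ is the inner product of $\ell^2$. It suffices to prove that
$\mathfrak c\lesssim A$ and $\Sigma\lesssim|\Omega|\log(2N(\cT))$.

\smallskip\noindent\textbf{Step 1.} Let $H_t(x)\in[0,1]$ be the probability, given $X_t=x$, that
$X_T\in\Omega_T$ for some $T\ge t$. Off $\cT$ we have $\partial_tH=-\Delta H$. At $T\in\cT$ the
function $H$ drops by some $\pi_T\ge0$ supported in $\Omega_T$, and $H=0$ after the last such time.
Following $\|H_t\|_1$ and $\|H_t\|_2^2$ in time, we find
\[
\mathfrak c=\|H_{t_0}\|_1=\sum_T\|\pi_T\|_1\le|\Omega|<\infty,\qquad
\int\|\nabla H\|_2^2\,dt\le\mathfrak c .
\]
Let $\varphi:=1-1/u$. Then $\varphi_T\ge1/2$ on $\Omega_T$, and $\|\nabla\varphi\|_2^2\le4\cE(u)$.
Following $(H_t,\varphi_t)$ in time, we obtain
\[
\frac{\mathfrak c}2\le\sum_T(\pi_T,\varphi_T)
=(H_{t_0},\varphi_{t_0})+\int\big[(\nabla H,\nabla\varphi)+(H/u,\dv\Phi+\Psi)\big]\,dt .
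\]
We sum by parts and use $|\nabla_i(H/u)|\le|\nabla_iH|+|\nabla_i\varphi|$. The right-hand side is then
$O(A+\sqrt{A\mathfrak c})$, whence $\mathfrak c\lesssim A$.

\smallskip\noindent\textbf{Step 2.} For $J\subseteq\cT$ write $\Omega_J:=\bigcup_{T\in J}\Omega_T$.
The dual of \eqref{eq:stein} says that, for any choice of times $t_T\ge0$,
\begin{equation}\label{eq:dual}
\Big\|\sum_{T\in J}Q_{t_T}\ind{\Omega_T}\Big\|_2\lesssim|\Omega_J|^{1/2}.
\end{equation}
If $\max J\le t\le\min J'$, we write $Q_{T'-T}=Q_{t-T}Q_{T'-t}$. By \eqref{eq:dual}, the pairs in
$J\times J'$ contribute $O(|\Omega_J|+|\Omega_{J'}|)$ to $\Sigma$.

Let $J_j:=\cT\cap[2^j,2^{j+1})$. By repeated bisection of $J_j$, the pairs inside $J_j$ contribute
$O(|\Omega_{J_j}|\log(2N(\cT)))$. The pairs from adjacent sets $J_j,J_{j+1}$ contribute
$O(|\Omega|)$ in total. For $T\in J_j$ and $T'\in J_{j'}$ with $j'\ge j+2$ we use
\[
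Q_{T'-T}=Q_{T'}-Q_{T'-2^{j'}}\,\Delta Q_{2^{j'}-2^{j+1}}\int_0^TQ_{2^{j+1}-t}\,dt .
\]
The first terms contribute at most
$\sum_{T'}(\ind\Omega,Q_{T'}\ind{\Omega_{T'}})\le|\Omega|$. For the second terms we use
\eqref{eq:dual} together with
\[
\|\Delta Q_{2^{j'}-2^{j+1}}\|_{\ell^2\to\ell^2}\lesssim2^{-j'},\qquad
\Big\|\sum_{T\in J_j}\int_0^TQ_{2^{j+1}-t}\ind{\Omega_T}\,dt\Big\|_2\le2^{j+1}|\Omega_{J_j}|^{1/2}.
\]
Their contribution is thus
$\lesssim\sum_{j<j'}2^{j-j'}|\Omega_{J_j}|^{1/2}|\Omega_{J_{j'}}|^{1/2}\lesssim|\Omega|$.
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proof}

From now on $\eps$ is a fixed small absolute constant, and $f\ge0$ is finitely supported. This is no
loss, by monotone convergence. The map $\beta\mapsto\tau$ is a decreasing bijection of $(0,\infty)$,
and we use $\tau$ as the time variable. By \eqref{eq:size},
\[
\kappa\simeq\min\{d,\tau d\},\qquad V/\tau\simeq1/\rho .
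\]
Choose an absolute integer $n_0\ge4$ such that $\min\{d,\tau d\}\ge n_0$ implies $\eps^2qd\ge1$ and
$\kappa\ge\kappa_0$, and such that $\tau\ge n_0$ implies $\beta\le1$.
The dimensions $d<n_0$ are covered by the classical weak type inequality.
The radii with $r^2<2n_0$ give only $O(1)$ distinct contractions of $\ell^1$.
So we may assume that $d\ge n_0$ and $r^2\ge2n_0$.

Let $I$ be the interval corresponding to $n_0/d\le\tau\le d^5$. Then
\[
\Gamma_I\lesssim1+\int_{n_0/d}^{d^5}\min\{d,\tau d\}^{-1/10}\,\frac{d\tau}\tau\lesssim1 .
\]
Since $\partial_\tau=-V^{-1}\partial_\beta$, Proposition \ref{pro:ent} supplies the hypothesis of
Proposition \ref{pro:cap}, with $A\lesssim\|f\|_1$. Thus for finite $\cT\subset[n_0/d,d^5]$ we have
\begin{equation}\label{eq:K}
\big|\{\sup_{\tau\in\cT}K^\circ_\beta*f>1\}\big|\lesssim\log(2N(\cT))\|f\|_1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
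\textbf{Step 1.} Suppose that $\II\subseteq(0,d^3]$, and write $n=\lfloor r^2\rfloor$.
If $N(\II)\le d$, we attach to $r\in\II$ the time $\tau=r^2/d$. Otherwise we attach to it the largest
integer power $\tau$ of $1+1/d$ not exceeding $n/d$, so that $|n-\tau d|\le\tau$.
In both cases $\tau\in[n_0/d,d^5]$ and $b|n-\tau d|\le1$. The resulting set of times has
$N(\cT)\lesssim\min\{N(\II),d\}$. The theorem now follows from Proposition \ref{pro:dom} and
\eqref{eq:K}.

\smallskip\noindent\textbf{Step 2.} Large radii are reduced to Step 1 by passing through $\RR^d$.
Let $M_r$ be the average over the ball of radius $r$ in $\RR^d$. Let $C(\II,d)$ be the weak type
$(1,1)$ constant of $\sup_{r\in\II}|M_r\,\cdot\,|$; it is invariant under dilations of $\II$.
Enlarging the radius by the factor $1+1/d$ multiplies the volume by at most $e$. The localization
theorem of Naor and Tao \cite[Theorem 1.3]{NT} therefore gives
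\begin{equation}\label{eq:NT}
C(\II,d)\lesssim1+\sup_{r>0}C(\II\cap[r,dr],d).
\end{equation}

For $r\ge d^{3/2}$ the number $|B_r|$ is comparable to the volume of the ball of radius $r$.
If $g\ge0$ is a function on $\RR^d$ and $f(x)$ is its integral over the unit cube centered at
$x\in\ZZ^d$, then for all $x'$ in that cube
\[
\cM_rf(x)\lesssim M_{(1+1/d)r}\,g(x'),\qquad M_rg(x')\lesssim\cM_{(1+1/d)r}f(x).
\]
Consequently,
\begin{equation}\label{eq:trans}
\cC(\II,d)\lesssim C(\II,d)\lesssim\cC((1+1/d)\II,d),\qquad\II\subseteq[d^{3/2},\infty).
\end{equation}
Each set in \eqref{eq:NT} can be dilated into $[d^{3/2},d^{5/2}]$, and is then covered by the second
inequality in \eqref{eq:trans} and Step 1. The first inequality in \eqref{eq:trans} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
\textbf{Step 1.} We first extend \eqref{eq:K} to all $\cT\subset[n_0/d,\infty)$.
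Let $\tau\ge d^5$, so that $\beta\tau\simeq b\tau\simeq1$. For $j\in\ZZ_+$, estimate \eqref{eq:BE}
gives
\[
|B_{\sqrt{j\tau}}|\,\vartheta(\beta)^{-d}e^{-\beta j\tau}
=\EE\big[e^{-\beta(j\tau-|x|^2)}\ind{|x|^2\le j\tau}\big]\lesssim\kappa^{-1/2}.
\]
Splitting $\ZZ^d$ into the shells $(j-1)\tau\le|x|^2<j\tau$, we get
\[
K^\circ_\beta*f\lesssim\sum_{j\ge1}\jap{j-d}^{-20}\cM_{\sqrt{j\tau}}f .
\]
For each $j$ we apply Theorem \ref{thm:1} to the radii $\sqrt{j\tau}$, $\tau\in\cT$, at the level
$c\jap{j-d}^{18}$. Summation over $j$ proves the extension.

\smallskip\noindent\textbf{Step 2.} Next we continue $K_\beta^\circ$ to complex parameters.
By Taylor's formula for $\log\vartheta$, for real $z>0$ we have
\[
K^\circ_z=\sqrt{\kappa(z)}\int\gamma_{z+\mathrm ib(z)\xi}\,
\exp\Big(-d\,b(z)^2\xi^2\int_0^1(1-t)\bV(z+\mathrm itb(z)\xi)\,dt\Big)\,d\hat k(\xi),
\]
where $b(z)=\eps(1-e^{-z})$ and $\kappa(z)=b(z)^2\bV(z)d$. Fix $\beta$, and let $\alpha D_\beta$
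denote the concentric dilate of $D_\beta$. By \eqref{eq:disc2} the formula defines a holomorphic
function of $z\in\frac12D_\beta$, and the exponential has modulus at most $e^{-\kappa\xi^2/4}$.
The measure $\hat k$ has a bounded density. Thus $K_z^\circ$ is an integral of kernels
$\gamma_\zeta$, $\zeta\in D_\beta$, against a complex measure of total variation $O(1)$.

The multiplier of $\gamma_\zeta$ is
$\hat\gamma_\zeta(\theta)=\prod_{i,a}(1-4\bs_a(\zeta)\sin^2\pi\theta_i)$.
Let $S:=\sum_i\sin^2\pi\theta_i$. The first bound in \eqref{eq:disc2} gives
$|\hat\gamma_\zeta|\le e^{-\tau S}$ and $|\hat\gamma_\zeta-1|\le e^{3\tau S}-1$, while $Q_\tau$ has
the multiplier $e^{-4\tau S}$. Therefore
\[
K_z^\circ*f=m(z)Q_\tau f+T_zf,\qquad z\in\tfrac12D_\beta,
\]
where $m(z):=\sum_xK^\circ_z(x)$ is holomorphic and bounded, and the multiplier of $T_z$ is
$O(\min\{\tau S,(\tau S)^{-1}\})$.

Let $\beta_j$, $j\ge0$, correspond to $\tau_j=(1+c_1)^j2n_0/d$. Here $c_1>0$ is an absolute constant,
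so small that the intervals $I_j:=\RR\cap\frac18D_{\beta_j}$ cover the range $\tau\ge2n_0/d$.
On $I_j$ we have $|\tau-\tau_j|\le\tau_j/2$, by \eqref{eq:disc2}. By Cauchy's formula, the supremum of
$|T_zf(x)|^2$ over $\frac14D_{\beta_j}$ is controlled by its mean over the boundary of
$\frac12D_{\beta_j}$. We sum over $j$ using Plancherel's theorem, and apply \eqref{eq:stein}.
This gives
\[
\|f^*\|_2\lesssim\|f\|_2,\qquad\text{where}\quad
f^*:=\sup_j\sup_{z\in\frac14D_{\beta_j}}|K^\circ_z*f| .
\]

\smallskip\noindent\textbf{Step 3.} Put $\Lambda:=10+\|f\|_2^2/\|f\|_1$ and
$L:=\lceil\log_2\Lambda\rceil$. Divide each $I_j$ into $2L^2$ equal parts, and let $\cT$ be the set of
times $\tau$ corresponding to the endpoints of these parts. Then $N(\cT)\lesssim L^2$.
By Steps 1 and 2, outside a set of size
\[
\lesssim\|f\|_1\log(2L)+\Lambda^{-2}\|f\|_2^2\lesssim\|f\|_1\log\log\Lambda
\]
we have both $f^*(x)\le\Lambda$ and $\sup_{\tau\in\cT}K^\circ_\beta*f(x)\le1$.

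Fix such an $x$. On $I_j$ the function $z\mapsto K_z^\circ*f(x)$ differs from its Taylor polynomial of
degree $L$ at $\beta_j$ by at most $2^{-L}\Lambda\le1$. The polynomial is thus bounded by $2$ at the
chosen points. By Markov's inequality for the derivative of a polynomial, it is bounded by $4$ on
$I_j$. Hence $K_\beta^\circ*f(x)\le5$ whenever $\tau\ge2n_0/d$. Proposition \ref{pro:dom} now gives
$\cM_rf(x)\lesssim1$ for all $r^2\ge2n_0$. Replacing $f$ by $Cf/\lambda$ completes the proof.
\end{proof}

\appendix
\section{}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:P}]
Put $z=e^{-\zeta}$, and for odd $c\in\ZZ$ let
$\psi(c):=\sum_{m\ge0}(-1)^mz^{m^2+cm}$. The same sum over all $m\in\ZZ$ vanishes, by the symmetry
$m\mapsto-c-m$. Thus
\begin{equation}\label{eq:psi}
\psi(c)+\psi(-c)=1,\qquad1-\psi(c)=z^{c+1}\psi(c+2).
\end{equation}
The kernel of $(1+\bs_a\Delta)^{-1}$ is $\coth(a\zeta/2)(-z^a)^{|m|}$, and so
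\begin{equation}\label{eq:Pform}
P_a(l,\zeta)=\coth(a\zeta/2)\big(\psi(2l+a)-\psi(2l-a)\big).
\end{equation}
This is even in $l$, and we assume that $l\ge0$.

\smallskip\noindent\textbf{Step 1.} For the upper bound it suffices to show that
\begin{equation}\label{eq:dpsi}
|\psi(c+2)-\psi(c)|\lesssim\rho|z|^{|c+1|},\qquad\zeta\in D_\beta .
\end{equation}
Indeed, the bracket in \eqref{eq:Pform} is a sum of $a$ such differences, each with $|c+1|\ge j$.
It is then $O(\eta_a|z|^j)$, whereas $|\coth(a\zeta/2)|\lesssim1/\eta_a$.

By \eqref{eq:psi} we may assume in \eqref{eq:dpsi} that $c\ge-1$. The difference equals
\[
\sum_{m\ge1}(-1)^{m-1}\phi(m),\qquad\phi(t):=e^{-\zeta(t^2+ct)}(1-e^{-2\zeta t}).
\]
We have $|\phi(m)|\lesssim\rho m|z|^{c+1+(m-1)(c+3)}$, which gives \eqref{eq:dpsi} if
$\beta(c+3)\ge1$. Otherwise $\rho\simeq\beta$ and $|z|^{c+1}\simeq1$.
Let $g(t):=\beta(t^2+ct)$. For $t\ge1$ we have $g'\ge\beta t$ and $tg'\lesssim1+g$, whence
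$|\phi''|\lesssim\beta g'(1+g)e^{-g/2}$. The alternating sum is
\[
\tfrac12\phi(1)+\tfrac12\sum_{m\ge1}\big(\phi(2m-1)-2\phi(2m)+\phi(2m+1)\big),
\]
and its modulus is at most $|\phi(1)|+\int_1^\infty|\phi''|\lesssim\beta$.

\smallskip\noindent\textbf{Step 2.} For the lower bound let $\zeta=\beta$. Each factor in
\eqref{eq:jac} preserves the class of nonnegative even sequences that are nonincreasing for $l\ge0$.
So $U(l):=P_a(l,\beta)q^{l^2}$ belongs to this class, and
\[
q^{(l+1)^2}=(U+s_a\Delta U)(l+1)\le U(l).
\]
Thus $P_a(l,\beta)\ge q^{2l+1}\ge q^{j+a}$, which is enough if $q^a\ge1/4$.

Suppose that $q^a\le1/4$. Since $P_1\ge0$, formula \eqref{eq:Pform} shows that $\psi$ is
nondecreasing. By \eqref{eq:psi} we get $1/2\le\psi(c)\le1$ for $c\ge1$, and then
\[
1-\psi(2l-a)\ge q^j/2,\qquad1-\psi(2l+a)\le q^{2l+a+1}\le q^j/4 .
\]
Now \eqref{eq:Pform} gives $P_a(l,\beta)\ge q^j/4$.
\end{proof}

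\begin{thebibliography}{99}

\bibitem{Ald} J.M.\ Aldaz,
\textit{The weak type $(1,1)$ bounds for the maximal function associated to cubes grow to infinity
with the dimension.} Ann.\ of Math.\ 173 (2011), 1013--1023.

\bibitem{BMSW2} J.\ Bourgain, M.\ Mirek, E.M.\ Stein, B.\ Wr\'obel,
\textit{On discrete Hardy--Littlewood maximal functions over the balls in $\ZZ^d$: dimension-free
estimates.} Geometric Aspects of Functional Analysis, Lecture Notes in Math.\ 2256, Springer, 2020.

\bibitem{BMSW4} J.\ Bourgain, M.\ Mirek, E.M.\ Stein, B.\ Wr\'obel,
\textit{On the Hardy--Littlewood maximal functions in high dimensions: continuous and discrete
perspective.} Springer INdAM Ser.\ 45 (2021), 107--148.

\bibitem{HNW} M.\ Hormozi, J.\ Niksi\'nski, B.\ Wr\'obel,
\textit{Dimension-free estimates for full discrete maximal functions associated with Euclidean balls
and spheres.} arXiv:2609.10763.

\bibitem{IS} A.S.\ Iakovlev, J.O.\ Str\"omberg,
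\textit{Lower bounds for the weak type $(1,1)$ estimate for the maximal function associated to cubes
in high dimensions.} Math.\ Res.\ Lett.\ 20 (2013), 907--918.

\bibitem{JS} K.\ Jin, Q.\ Su,
\textit{Full-radius dimension-free maximal inequalities for discrete Euclidean balls.}
arXiv:2609.08433.

\bibitem{KMPW} D.\ Kosz, M.\ Mirek, P.\ Plewa, B.\ Wr\'obel,
\textit{Some remarks on dimension-free estimates for the discrete Hardy--Littlewood maximal
functions.} Israel J.\ Math.\ 254 (2023), 1--38.

\bibitem{MSW} M.\ Mirek, T.Z.\ Szarek, B.\ Wr\'obel,
\textit{Dimension-free estimates for discrete maximal functions related to normalized sampled
gaussians.} arXiv preprint, 2025.

\bibitem{MSWc} M.\ Mirek, T.Z.\ Szarek, B.\ Wr\'obel,
\textit{Dimension-free estimates for discrete maximal functions over cubes in $\ZZ^d$.}
arXiv:2609.24030.

\bibitem{Mo} J.\ Moser,
\textit{A Harnack inequality for parabolic differential equations.}
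Comm.\ Pure Appl.\ Math.\ 17 (1964), 101--134.

\bibitem{NT} A.\ Naor, T.\ Tao,
\textit{Random martingales and localization of maximal inequalities.}
J.\ Funct.\ Anal.\ 259 (2010), 731--779.

\bibitem{NW} J.\ Niksi\'nski, B.\ Wr\'obel,
\textit{Dimension-free estimates for discrete maximal functions and lattice points in
high-dimensional spheres and balls with small radii.} J.\ Math.\ Pures Appl.\ 214 (2026), 1--60.

\bibitem{SS} D.\ Spector, C.B.\ Stockdale,
\textit{The weak-type $(1,1)$ bound for the Hardy--Littlewood maximal function is
$O(\sqrt n\log n)$.} arXiv:2609.05377.

\bibitem{St} E.M.\ Stein,
\textit{Topics in harmonic analysis related to the Littlewood--Paley theory.}
Princeton University Press, 1970.

\bibitem{StStr} E.M.\ Stein, J.O.\ Str\"omberg,
\textit{Behavior of maximal functions in $\RR^n$ for large $n$.} Ark.\ Mat.\ 21 (1983), 259--269.

\bibitem{WYZ} Z.\ Wang, J.\ Yu, F.\ Zhang, X.\ Zhang, S.\ Zhao,
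\textit{The Lebesgue differentiation theorem in infinite dimensions.} arXiv:2612.15441.

\end{thebibliography}
\end{document}
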